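\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}

\def\real{\mathbb{R}}
\def\integer{\mathbb{Z}}
\def\var{\mathrm{var}}
\def\dist{\mathrm{dist}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}

\begin{document}
\title[Linear response in nonpositive curvature]{Smoothness of entropy and linear response for geodesic flows in nonpositive curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the topological entropy of the geodesic flow is a $C^\infty$ function of the parameter along any $C^\infty$ path of nonpositively curved metrics on a closed manifold. In rank one, the averages of smooth observables for the measure of maximal entropy are also $C^\infty$, so that linear response holds to every order. In negative curvature these facts are due to Katok, Knieper, Pollicott and Weiss, and to Contreras. Their proofs use structural stability, which fails here. We also show that the volume entropy has a Taylor expansion of every order at each rank one metric of nonpositive curvature, along arbitrary smooth perturbations.
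\end{abstract}
\maketitle

\section{Introduction}

The geodesic flow of a closed negatively curved manifold $(M,g)$ is Anosov, and it has a unique measure of maximal entropy $\mu$. When $g=g_t$ depends smoothly on a parameter, one asks how regular the topological entropy $h(t)$ and the measure $\mu_t$ are. Katok, Knieper, Pollicott and Weiss \cite{KKPW} proved in 1989 that $h(t)$ is $C^\infty$. Contreras \cite{Co} obtained smoothness of equilibrium states, and in particular {\it linear response} (differentiability of $t\mapsto\int\psi\,d\mu_t$ for smooth $\psi$). Formulas for $h'$ and $h''$ are in \cite{KKW} and \cite{Po}.

Both questions make sense in nonpositive curvature, since Knieper \cite{Kn} showed that the measure of maximal entropy is still unique if the metric has rank one (see \S\ref{defs} for definitions). However, the proofs in \cite{KKPW,Co} start from an orbit equivalence between the flows, and there may be none. For example, take a nonpositively curved surface of genus two which contains a flat cylinder. Interpolating linearly between the logarithms of the conformal factors joins it to a hyperbolic metric through negatively curved ones, and the continuum of closed geodesics disappears at once. In higher dimension the fundamental group need not even be hyperbolic.

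The comparison argument of \cite{KKW} is more robust, and Schapira and Tapie \cite{ST} used it to get $C^1$ regularity of the entropy on a class of noncompact manifolds. In view of \cite{KKW} and \cite{Kn}, we regard $C^1$ regularity of $h$ in rank one as essentially known. To our knowledge, no further regularity of $h$, and no differentiability of $\mu_t$, had been established for rank one metrics whose flow is not Anosov.

This article settles both questions. Along a smooth path of rank one metrics of nonpositive curvature, $h(t)$ and $\int\psi\,d\mu_t$ are $C^\infty$, endpoints included (Corollary~\ref{path}). For the entropy no assumption on the rank is needed (Theorem~\ref{anyrank}). The main result, Theorem~\ref{main}, also covers families which leave nonpositive curvature. It says that the volume entropy agrees with a $C^\infty$ function up to an error which is stretched exponentially small in the inverse distance to the nonpositively curved parameters.

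The method comes from the work of Baladi and Smania \cite{BS} on piecewise expanding interval maps. They pull the perturbation back to one fixed dynamical system, so that only a potential depends on $t$. They control this dependence by proving that the {\it infinitesimal conjugacy}, which solves a twisted cohomological equation, is H\"older. Then they read $\int\psi\,d\mu_t$ as the $s$-derivative of a pressure depending on $(t,s)$. (For Anosov flows the scheme goes back to \cite{KKPW,Co}.) We have no conjugacy, so we apply the scheme to a sequence of horseshoes. Roughly speaking, the $L$-th horseshoe consists of the geodesics which pass near a fixed rank one vector in every time interval of length $L$. Its conjugacy obeys bounds which are polynomial in $L$, while the entropy it misses is exponentially small in $L$. These two facts together force smoothness, as in Bernstein's inverse theorems of approximation theory.

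Section~\ref{conj} constructs the horseshoes and proves the polynomial bounds (Proposition~\ref{holder}). The coding adapts the nice sets of Rivera-Letelier \cite{RL} and Dobbs \cite{Do}. Free semigroups with exponent close to $h$ were obtained in much greater generality by Yang \cite{Ya}, but we need a rate, uniformly in the metric. Section~\ref{press} contains the main theorem and the exponential estimate (Lemma~\ref{key}). Section~\ref{formula} gives formulas for the derivatives, and Section~\ref{rank} treats higher rank. Two lemmas of a general nature are proved in the appendix.

We do not decide whether $h$ is analytic along analytic paths, as it is in negative curvature \cite{KKPW}. Also, for metrics with some positive curvature our result concerns the volume entropy only, and not the topological entropy.

\section{Definitions and notations -- Polynomial bounds on the infinitesimal conjugacy}\label{conj}

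\subsection{Formal definitions}\label{defs}

Let $M$ be a closed connected manifold of dimension $n\ge2$, with universal cover $X$ and deck group $\Gamma$. A {\it smooth family} $g_t$ is a family of Riemannian metrics on $M$, indexed by $t$ near $0$ in $\real^\nu$, which is jointly $C^\infty$ in $t$ and the point. Let $d_t$ be the distance on $X$. The {\it volume entropy} $h(t)=h(g_t)$ is the exponential growth rate of the volume of balls in $X$. It is also the abscissa of convergence of $\sum_{\gamma\in\Gamma}e^{-zd_t(p,\gamma p)}$, and it is continuous in $t$.

A unit vector of a nonpositively curved metric has {\it rank one} if its geodesic carries no nonzero parallel Jacobi field orthogonal to it. The metric has rank one if it has such a vector. Both conditions are open among nonpositively curved metrics. We use two known results.

\begin{itemize}
\item If $g_t$ is nonpositively curved, then $h(t)$ is the topological entropy of its geodesic flow, and $h(t)>0$ unless $g_t$ is flat \cite{Ma}.
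\item If $g_t$ also has rank one, then the flow has a unique probability measure of maximal entropy $\mu_t$, and $\mu_t$ has full support in the unit tangent bundle (\cite{Kn}, see also \cite{BCFT}).
\end{itemize}
We view $\mu_t$ as a measure on $TM$.

Until Section~\ref{rank}, $g_t$ is a smooth family and $g_0$ is nonpositively curved of rank one. We call $t$ {\it small} if $|t|\le2\epsilon$, where $\epsilon>0$ will be decreased finitely many times. We assume that the norms defined by the $g_t$ are within a factor $1.1$ of each other for small $t$. Put
$$
\cN=\{t\mid |t|\le\epsilon,\ g_t\mbox{ is nonpositively curved}\}\,.
$$
This set is compact, and we may assume that $g_t$ has rank one for $t\in\cN$.

Fix a real function $\psi\in C^\infty(TM)$. Only its values near the unit bundles matter, so we take it compactly supported. The choice of $\epsilon$ will not depend on $\psi$. Geodesics have unit speed unless we say otherwise, and $\int_c\psi$ means $\int\psi(\dot c(u))\,du$.

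Most objects below depend on a parameter $t_0\in\cN$ and on a large integer $L$. Constants called $C$ or $C_k$ are independent of $t_0$, $t$, $L$ and of the group elements involved, and so is the meaning of ``$L$ large''. We call a function {\it tame} if it is smooth and, for each $k$, its derivatives of order at most $k$ are bounded by $L^{C_k}$. Derivatives on $X$ are taken in the lifts of a finite atlas of $M$.

\subsection{Long geodesic segments}

\begin{lemma}\label{tame}
Let $t_0\in\cN$, let $L$ be large, and let $|t-t_0|<L^{-3}$. Then the injectivity radius of $(X,g_t)$ exceeds $10L$. For $1<d_t(x,y)<10L$, let $c$ be the minimizing $g_t$-geodesic from $x$ to $y$. Then $d_t(x,y)$, $I_t(x,y)=\int_c\psi$, and the tangent vectors of $c$ at $x$ and $y$ are tame functions of $(t,x,y)$.
\end{lemma}

\begin{proof}
The sectional curvature of $g_t$ is at most $CL^{-3}$, so there are no conjugate points within length $15L$. A $g_t$-geodesic $c$ has $g_{t_0}$-acceleration at most $CL^{-3}$, and the Hessian of $\frac12d_{t_0}(c(0),\cdot)^2$ is at least $g_{t_0}$. Hence $u\mapsto d_{t_0}(c(0),c(u))^2$ is strictly convex on $[0,30L]$, and there is no geodesic loop of length at most $30L$. Klingenberg's lemma gives the first claim, and smoothness follows.

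Put $\lambda=(t,x,y)$ and parametrize $c=c_\lambda$ by $[0,1]$, so that $|\dot c|<10L$. Give $\real^\nu\times X$ the torsion-free connection whose Christoffel symbols are those of $g_t$ when all indices refer to $X$, and zero otherwise. The curves $u\mapsto(t,c_\lambda(u))$ are geodesics for this connection. Its curvature tensor $\mathsf R$ has bounded covariant derivatives of each order, since $M$ is compact.

Let $Y(u)$ be a covariant derivative of order $k\ge1$ of $\lambda\mapsto(t,c_\lambda(u))$. Differentiating the geodesic equation and commuting derivatives, we get
$$
Y''+\mathsf R(Y,\dot c)\dot c=G\,,
$$
where $G$ is a finite sum of bounded tensors evaluated on $\dot c$, on derivatives $\widetilde Y$ of order less than $k$, and on the $\widetilde Y'$. The $\real^\nu$-component of $Y$ is parallel and bounded, and we move its contribution into $G$. Then $Y$ is tangent to $X$, and $\mathsf R$ is the curvature of $g_t$. Wherever $Y\ne0$ we have
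$$
|Y|''\ge\langle Y'',Y\rangle/|Y|\ge-|G|-CL^{-1}|Y|\,.
$$
The values $Y(0)$ and $Y(1)$ are bounded by some $C_k$. The maximum principle on each component of $\{Y\ne0\}$ gives
$$
\sup|Y|\le C_k+\sup|G|+CL^{-1}\sup|Y|\,,
$$
and the last term can be absorbed. Also $\sup|Y'|\le2\sup|Y|+\sup|Y''|$. By induction on $k$, all the $Y$ and $Y'$ are bounded by powers of $L$. To conclude, write $d_t(x,y)=|\dot c|$ and $I_t(x,y)=|\dot c|\int_0^1\psi(\dot c/|\dot c|)\,du$.
\end{proof}

By the flat strip theorem, $g_0$ has only countably many closed rank one geodesics. So we can fix a rank one unit vector $v\in T_pX$ for $g_0$ whose projection to $TM$ is not periodic. Take $g_0$-normal coordinates at $p$ with $v=\partial/\partial x_n$, and put
$$
\Sigma=\{x\mid x_n=0,\ |x|\le\rho\}\,.
$$
Here $\rho<1/100$ is so small that, on $\{|x|\le2\rho\}$ and for small $t$, lengths and angles are within a factor $2$ of the Euclidean ones. Let $V(r)$ be the set of nonzero vectors based at points $x\in\Sigma$ with $|x|<r$ which make a Euclidean angle less than $r$ with $v$. A geodesic {\it crosses} $\gamma V(r)$ if it has a tangent vector in this set.

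Fix $t_0\in\cN$. The distance $d$, the segments $[x,y]$, the angles, and the compactification $\overline X=X\cup\partial X$ refer to $g_{t_0}$. We put $|\gamma|=d(p,\gamma p)$, and we write $e(x,q)$ for the unit vector at $x$ pointing to $q\in\overline X$. The lower and the upper curvature bound give, respectively:
\begin{enumerate}
\item[(C1)] The map $x\mapsto e(x,q)$ is Lipschitz on $\Sigma$, uniformly in $t_0$ and in $q$ with $d(p,q)\ge2$.
\item[(C2)] If $d(q,q')<d(x,q)$, then $\angle_x(q,q')\le2d(q,q')/d(x,q)$.
\end{enumerate}
For $T\ge T_0\ge2$, to be chosen, set
\begin{align*}
C^\pm(r)&=\{q\in\overline X\mid d(p,q)>T_0,\ \angle(e(p,q),\pm v)<r\}\,,\\
\cA(r)&=\{a\in\Gamma\mid |a|>T,\ ap\in C^+(r),\ a^{-1}p\in C^-(r)\}\,.
\end{align*}
Replacing $v$ by $-v$ exchanges $C^+$ with $C^-$ and $\cA(r)$ with $\cA(r)^{-1}$. We use this symmetry freely. The next lemma is a quantitative form of Ballmann's lemma on geodesics near a rank one geodesic \cite[Chapter III]{Ba}.

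\begin{lemma}\label{cross}
One can choose $T_0$, $\rho$, and constants $\kappa>0$, $K\ge4$, $0<r_0\le\rho/K$ so that the following holds for all $t_0\in\cN$, $r\le r_0$ and $T\ge T_0$.
\begin{enumerate}
\item[(a)] Let $q^\pm\in C^\pm(r)\cap X$. The function $f=d(q^-,\cdot)+d(\cdot,q^+)$ on $\Sigma$ satisfies $D^2f\ge2\kappa$ and $|Df(0)|\le\kappa\rho/4$. For $x\in\Sigma$, the vector $e(x,q^\pm)$ makes a Euclidean angle less than $\pi/4$ with $\pm v$.
\item[(b)] If $a\in\cA(r)$ and $q\in C^+(r)$, then $[p,aq]$ crosses $aV(Kr)$, and
$$
\angle_p(ap,aq)\le K^2r/T\,,\qquad d(p,aq)\ge|a|+d(p,q)-1\,.
$$
\item[(c)] If a $g_{t_0}$-geodesic crosses $V(r)$, and crosses $aV(r)$ more than $T+1$ units of time later, then $a\in\cA(Kr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w\in T_xX$ be a unit vector, with geodesic $c$, and let $\xi\in T_xX$. Let $Q_w(\xi)$ be the minimum of
$$
\int_0^{T_0-1}\bigl(|Y'|^2-\langle\mathsf R(Y,\dot c)\dot c,Y\rangle\bigr)\,du
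$$
over the normal fields $Y$ along $c$ with $Y(0)=\xi^\perp$. The minimum is attained at the unique such Jacobi field with $Y'(T_0-1)=0$. Thus $Q_w$ is a quadratic form which depends continuously on $(t_0,w)$.

For $g_0$, the kernel of $Q_v+Q_{-v}$ on $v^\perp$ consists of the vectors whose parallel extension is a Jacobi field on $[1-T_0,T_0-1]$. These subspaces decrease with $T_0$, and their intersection is trivial because $v$ has rank one. Fix $T_0$ for which the kernel is trivial.

The integrand above is nonnegative. So the Hessian of $d(q,\cdot)$ at $x$ is at least $Q_{e(x,q)}$ when $d(x,q)\ge T_0-1$. If $q^\pm\in C^\pm(\rho)$ and $x\in\Sigma$, then (C1) shows that $e(x,q^\pm)$ is $O(\rho)$-close to $\pm v/|v|$. In particular the gradient of $f$ in $X$ is $O(\rho)$, so its Riemannian and Euclidean Hessians differ by $O(\rho)$. For $\rho$ and $\epsilon$ small we get $D^2f\ge2\kappa$ for some $\kappa>0$, and the bound on the angles. Since $|Df(0)|\le4r$, (a) holds if $r_0\le\kappa\rho/16$.

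It follows that $f$ has its minimum at an interior point $x$ of $\Sigma$, with $|x|\le2r/\kappa$. The unit vectors $-e(x,q^-)$ and $e(x,q^+)$ have the same projection to $T_x\Sigma$ and point to the same side of $\Sigma$, so they are equal. By (C1), $[q^-,q^+]$ therefore crosses $V(Kr/2)$, for a suitable $K\ge4$. Passing to the limit, it crosses $V(Kr)$ also when $q^+\in\partial X$. Take $q^-=a^{-1}p$ and $q^+=q$, and apply $a$. Then $[p,aq]$ crosses $aV(Kr)$, and so passes within $2Kr$ of $ap$. Now (b) follows from (C2) and the triangle inequality.

In (c), let $x$ and $ay$ be the two foot points. Then $|a|>T+1-4r>T$. The direction of $e(x,ay)$ is $O(r)$-close to $v$, and by (C1) and (C2) so is that of $e(p,ap)$. The same applies to $a^{-1}$ and $-v$. Increase $K$ accordingly, and then decrease $r_0$.
\end{proof}

We now fix
$$
T=T_0+8K^4+256/\kappa+1/r_0\,.
$$
Since $v$ is transverse to $\Sigma$ and not periodic, we can then fix $r>0$ with $4K^2r\le r_0$, and decrease $\epsilon$, so that:
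\begin{enumerate}
\item[(C3)] The sets $\gamma V(4Kr)$, $\gamma\in\Gamma$, are disjoint. For small $t$, any two times at which a $g_t$-geodesic crosses their union differ by more than $T+2$.
\end{enumerate}

\subsection{The fixed dynamics}

\begin{lemma}\label{free}
For each $t_0\in\cN$ there is a free semigroup $\cS\subset\Gamma$ with $\cA(r/2)\subset\cS\subset\cA(4r)$.
\end{lemma}

\begin{proof}
Let $\cF$ be the semigroup generated by $\cA(3r)$. If $a\in\cA(3r)$ and $b\in\cA(4r)$, then Lemma~\ref{cross}(b) gives $|ab|>T$ and $abp\in C^+(4r)$. By induction and symmetry, $\cF\subset\cA(4r)$. The same lemma gives
\begin{equation}\label{add}
|ab|\ge|a|+|b|-1\,,\qquad\forall a,b\in\cF\,.
\end{equation}
Put $B^\pm(r)=C^\pm(r)\cap\partial X$. All angles in this proof are seen from $p$.

{\bf Step I.} Since $T\ge8K^4$, Lemma~\ref{cross}(b) gives
\begin{equation}\label{contr}
\angle(\gamma^{\pm1}p,\gamma^{\pm1}\zeta)\le r/2\,,\qquad\forall\gamma\in\cA(4K^2r)\,,\ \forall\zeta\in B^\pm(2r)\,.
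\end{equation}
Let $a,b\in\cF\cup\{1\}$ be distinct, with $|a|\le|b|$. We claim that
\begin{equation}\label{quot}
aB^+(2r)\cap bB^+(2r)\ne\emptyset\quad\Longrightarrow\quad a^{-1}b\in\cA(4K^2r)\,.
\end{equation}
Indeed, by Lemma~\ref{cross}(b) the ray from $p$ to a common point crosses $aV(4Kr)$ and $bV(4Kr)$, at times within $1/2$ of $|a|$ and $|b|$. (If $a=1$, the first crossing is at time $0$.) By (C3) the second crossing occurs more than $T+2$ after the first, and Lemma~\ref{cross}(c) applies. Combining (\ref{contr}) and (\ref{quot}), we get
\begin{equation}\label{nest}
aB^+(r)\cap bB^+(2r)\ne\emptyset\quad\Longrightarrow\quad bB^+(2r)\subset aB^+(2r)\,.
\end{equation}

{\bf Step II.} Join two elements $a,b$ of $\cF\cup\{1\}$ by an edge if $aB^+(r)$ meets $bB^+(r)$. Let $b_1,\dots,b_m$ be a simple path in this graph, and let $j$ minimize $|b_j|$. We claim that all the sets $b_iB^+(r)$ lie in $b_jB^+(2r)$. Removing $b_j$ leaves at most two shorter paths. By induction, the sets of each of them lie in one set $b_iB^+(2r)$ with $i\ne j$. This set meets $b_jB^+(r)$, and (\ref{nest}) proves the claim.

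Let $A^+$ be the union of the sets $bB^+(r)$ over the connected component of $1$. By the claim, $B^+(r)\subset A^+\subset B^+(2r)$. Left multiplication by $a\in\cF$ maps the graph into itself. So if $aA^+$ meets $A^+$, then $aA^+\subset A^+$. Symmetrically, there is a set $A^-$ with $B^-(r)\subset A^-\subset B^-(2r)$ such that, for $a\in\cF$, the set $a^{-1}A^-$ is contained in $A^-$ as soon as it meets $A^-$. Define the semigroup
$$
\cS=\{a\in\cF\mid aA^+\subset A^+,\ a^{-1}A^-\subset A^-\}\,.
$$
If $a\in\cA(r/2)$, then $a^{\pm1}B^\pm(r)\subset B^\pm(r)$ by (\ref{contr}), so $a\in\cS$.

{\bf Step III.} Call an element of $\cS$ a {\it generator} if it is not a product of two elements of $\cS$. By (\ref{add}) the generators generate $\cS$, and $1\notin\cS$. So it suffices to rule out a relation $aa'=bb'$, where $a\ne b$ are generators with $|a|\le|b|$, and $a',b'\in\cS\cup\{1\}$.

In such a relation, $aA^+\cap bA^+$ contains $aa'A^+$, and $aA^-\cap bA^-$ contains $A^-$. Put $\gamma=a^{-1}b$. Then $\gamma^{\pm1}A^\pm$ meets $A^\pm$, and $\gamma\in\cA(4K^2r)$ by (\ref{quot}). Now (\ref{contr}) gives $\gamma\in\cA(3r)\subset\cF$, and Step~II gives $\gamma\in\cS$. So $b=a\gamma$ is not a generator, a contradiction.
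\end{proof}

Let $\cE=\cE_{t_0,L}$ be the finite set of generators $a$ of $\cS$ with $|a|\le2L$. By (\ref{add}), each $b\in\cS$ with $|b|\le2L$ is a word in $\cE$. Our fixed dynamical system is the shift $\sigma$ on $\Omega=\cE^{\integer}$. We write $S_k\varphi=\sum_{j=0}^{k-1}\varphi\circ\sigma^j$, and $[w]=\{\omega\mid(\omega_0,\dots,\omega_{k-1})=w\}$ for $w\in\cE^k$. For $m\ge0$ put
$$
\var_m\varphi=\sup\{|\varphi(\omega)-\varphi(\omega')|\mid\omega_i=\omega'_i\mbox{ for }|i|<m\}\,.
$$
Let $\cH$ be the Banach algebra of H\"older functions on $\Omega$ defined by
$$
|\varphi|_\cH=\sup_{m\ge1}2^m\var_m\varphi\,,\qquad\|\varphi\|=\sup|\varphi|+|\varphi|_\cH\,.
$$
We use the same notation for vector valued functions. Note that $|\varphi|_\cH=0$ if $\varphi$ depends only on $\omega_0$.

\subsection{H\"older bounds on the infinitesimal conjugacy}

For $\omega\in\Omega$ define $\gamma_i\in\Gamma$ by $\gamma_0=1$ and $\gamma_{i+1}=\gamma_i\omega_i$, $i\in\integer$. The following is our counterpart of the H\"older estimate of \cite[\S2]{BS}.

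\begin{proposition}\label{holder}
There is $\beta\ge3$ such that, for $t_0\in\cN$, $L$ large and $|t-t_0|<L^{-\beta}$, there is a map $\pi_t:\Omega\to\Sigma$ with the following properties.
\begin{enumerate}
\item[(i)] The minimizing segments between the consecutive points $\gamma_i\pi_t(\sigma^i\omega)$ form a $g_t$-geodesic.
\item[(ii)] Put
$$
\tau_t(\omega)=d_t\bigl(\pi_t(\omega),\omega_0\pi_t(\sigma\omega)\bigr)\,,\qquad
\Psi_t(\omega)=I_t\bigl(\pi_t(\omega),\omega_0\pi_t(\sigma\omega)\bigr)\,.
$$
Then $\pi_t$, $\tau_t$ and $\Psi_t$ are tame functions of $t$ with values in $\cH$. Moreover $\tau_t\ge1$ and $|\tau_t|_\cH\le C$.
\item[(iii)] Let $c$ be a minimizing $g_t$-geodesic from $y_0$ to $b_1\cdots b_my_m$ which passes in order through the points $b_1\cdots b_jy_j$, where $y_j\in\Sigma$, $b_j\in\cS$ and $|b_j|\le2L$. Let $w\in\cE^k$ be the word representing $b_1\cdots b_m$. Then, for all $\omega\in[w]$,
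$$
|\mathrm{length}(c)-S_k\tau_t(\omega)|\le C\,,\qquad\Bigl|\int_c\psi-S_k\Psi_t(\omega)\Bigr|\le L^C\,.
$$
\end{enumerate}
\end{proposition}

The proof uses broken geodesics, with a Hessian whose diagonal dominates. This is a standard device for twist maps, see e.g. \cite{AMB}.

\begin{proof}
{\bf Step I.} Let $a,a'\in\cS$ with $|a|,|a'|\le2L$, let $x,y\in\Sigma$, and put
$$
f(\xi)=d_t(a^{-1}x,\xi)+d_t(\xi,a'y)\,,\qquad\xi\in\Sigma\,.
$$
By (C2) and the choice of $T$, we have $a^{-1}x\in C^-(r_0)$ and $a'y\in C^+(r_0)$. So Lemma~\ref{cross}(a) applies when $t=t_0$. In that case (C2) also bounds the mixed derivatives $D_xD_\xi f$ and $D_yD_\xi f$ by $16/T\le\kappa/16$.

If $\beta$ is large, Lemma~\ref{tame} shows that the first two derivatives of $f$ in $(x,\xi,y)$, and the tangent vectors at $\xi$, change by at most $1/L$ when $t_0$ is replaced by $t$. Thus
$$
D_\xi^2f\ge\kappa\,,\qquad|D_\xi f(0)|\le\kappa\rho/2\,,\qquad|D_xD_\xi f|,\ |D_yD_\xi f|\le\kappa/8\,.
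$$
Hence $f$ has a unique critical point $F_{a,a'}(t,x,y)$ in $\Sigma$, of norm at most $\rho/2$. By the implicit function theorem $F_{a,a'}$ is tame, and
\begin{equation}\label{eighth}
|D_xF_{a,a'}|\le1/8\,,\qquad|D_yF_{a,a'}|\le1/8\,.
\end{equation}
As in the proof of Lemma~\ref{cross}, the minimizing segments from $a^{-1}x$ to $\xi$ and from $\xi$ to $a'y$ form a geodesic if and only if $\xi=F_{a,a'}(t,x,y)$.

{\bf Step II.} By (\ref{eighth}), the system $x_i=F_{\omega_{i-1},\omega_i}(t,x_{i-1},x_{i+1})$, $i\in\integer$, is the fixed point equation of a contraction of $\Sigma^\integer$ for the supremum norm. Only finitely many maps $F_{a,a'}$ occur, so the solution is smooth in $t$. Put $\pi_t(\omega)=x_0$. By uniqueness $x_i=\pi_t(\sigma^i\omega)$, that is,
\begin{equation}\label{conjeq}
\pi_t(\omega)=F_{\omega_{-1},\omega_0}\bigl(t,\pi_t(\sigma^{-1}\omega),\pi_t(\sigma\omega)\bigr)\,.
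\end{equation}
This proves (i). For $m\ge2$, (\ref{eighth}) and (\ref{conjeq}) give $\var_m\pi_t\le\frac14\var_{m-1}\pi_t$. So $\|\pi_t\|\le C$. The triangle inequality then gives $|\tau_t|_\cH\le C$, and clearly $\tau_t\ge1$.

{\bf Step III.} Let $\alpha$ be a partial derivative of $t\mapsto\pi_t$ of order $k\ge1$, taken for each fixed $\omega$. For $k=1$ this is the {\it infinitesimal conjugacy}. Differentiating (\ref{conjeq}) gives the twisted cohomological equation
\begin{equation}\label{tce}
\alpha-J_-\cdot(\alpha\circ\sigma^{-1})-J_+\cdot(\alpha\circ\sigma)=G\,.
\end{equation}
Here $J_-=D_xF$ and $J_+=D_yF$, and $G$ is a polynomial in the derivatives of $F$ and the derivatives of $\pi_t\circ\sigma^{\pm1}$ of order less than $k$. The derivatives of $F$ are evaluated as in (\ref{conjeq}). By Steps I and II, their norms in $\cH$ are bounded by powers of $L$. By induction on $k$, we may assume that the same is true of $\|G\|$.

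From (\ref{eighth}) and (\ref{tce}) we get $\sup|\alpha|\le\frac43\sup|G|$ and, for $m\ge1$,
$$
2^m\var_m\alpha\le\tfrac12\,2^{m-1}\var_{m-1}\alpha+(\|J_-\|+\|J_+\|)\sup|\alpha|+\|G\|\,.
$$
Summing a geometric series, $\|\alpha\|\le L^{C_k}$. Since this holds for every $k$, Taylor's formula with integral remainder shows that $t\mapsto\pi_t$ is smooth with values in $\cH$. The same reasoning, with the chain rule and Lemma~\ref{tame}, applies to $\tau_t$ and $\Psi_t$. This proves (ii).

{\bf Step IV.} Let $\omega\in[w]$. The geodesic in (i) passes through points $b_1\cdots b_jy'_j$ with $y'_j\in\Sigma$, $0\le j\le m$. Write $b_j$ as a product of letters $a_i\in\cE$. By (\ref{add}), the corresponding arc has length at most
$$
\sum_i(1.1|a_i|+1)\le2\sum_i(|a_i|-1)\le2|b_j|\le4L\,.
$$
So this arc is minimizing, by Lemma~\ref{tame}. By Step~I, both $(y_j)$ and $(y'_j)$ solve $y_j=F_{b_j,b_{j+1}}(t,y_{j-1},y_{j+1})$ for $0<j<m$. Iterating (\ref{eighth}), we get
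$$
|y_j-y'_j|\le2\rho\cdot4^{-\min(j,m-j)}\,.
$$
The function $d_t$ is uniformly Lipschitz, and $I_t$ is $L^{C}$-Lipschitz. Summing over $j$ proves (iii).
\end{proof}

\section{Smoothness of the entropy and of $\mu_t$ via the pressure}\label{press}

We now apply the pressure argument of \cite{BS} to the potentials $s\Psi_t-z\tau_t$ on the fixed shift $\Omega$, and let $L$ tend to infinity.

\begin{theorem}\label{main}
Let $g_t$ be a smooth family of Riemannian metrics on a closed manifold $M$, with $g_0$ nonpositively curved and of rank one. There is $\epsilon>0$ such that the following holds, where $\cN$ is the set of $|t|\le\epsilon$ for which $g_t$ is nonpositively curved.
\begin{enumerate}
\item There are $H\in C^\infty(\real^\nu)$ and $C,\eta>0$ such that the volume entropy satisfies
$$
|h(t)-H(t)|\le C\exp\bigl(-\dist(t,\cN)^{-\eta}\bigr)\,,\qquad\forall|t|\le\epsilon\,.
$$
In particular, for $t\in\cN$ the topological entropy of $g_t$ is $H(t)$.
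\item For each $\psi\in C^\infty(TM)$ there is $R\in C^\infty(\real^\nu)$ such that $\int\psi\,d\mu_t=R(t)$ for all $t\in\cN$.
\end{enumerate}
\end{theorem}

A smooth path on $[0,1]$ extends smoothly to a larger interval, and $0\in\cN$ in the theorem. So we get at once:

\begin{corollary}\label{path}
If $g_t$, $t\in[0,1]$, is a smooth path of nonpositively curved rank one metrics, then the topological entropy and $\int\psi\,d\mu_t$ are $C^\infty$ on $[0,1]$, for each $\psi\in C^\infty(TM)$. If only $g_0$ is assumed to be nonpositively curved of rank one, then for each $k$ there is a polynomial $H_k$ with $h(t)=H_k(t)+O(|t|^{k+1})$.
\end{corollary}

\begin{proof}[Proof of Theorem~\ref{main}]
For each small $t$ and each $\gamma\in\Gamma$, choose a minimizing $g_t$-geodesic $c_{t,\gamma}$ from $p$ to $\gamma p$. Let $\delta(t,s)$ be the abscissa of convergence in $z$ of
\begin{equation}\label{series}
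\sum_{\gamma\in\Gamma}\exp\int_{c_{t,\gamma}}(s\psi-z)\,.
\end{equation}
Then $|\delta(t,s)-h(t)|\le|s|\sup|\psi|$, and $s\mapsto\delta(t,s)$ is convex by H\"older's inequality.

Fix $t_0\in\cN$ and $L$ large, and restrict to
\begin{equation}\label{range}
|t-t_0|<L^{-\beta}\,,\qquad|s|<L^{-\beta}\,.
\end{equation}
We increase $\beta$ so that $L^\beta$ exceeds both $\|\Psi_t\|$ and the bound $L^C$ in Proposition~\ref{holder}(iii). Let $P$ be the topological pressure on $\Omega$. By Lemma~\ref{key} below, $\cE\ne\emptyset$. Since $\tau_t\ge1$, we have
\begin{equation}\label{slope}
\partial_zP(s\Psi_t-z\tau_t)\le-1\,.
\end{equation}
So there is a unique number $Z(t,s)=Z_{t_0,L}(t,s)$ with
\begin{equation}\label{bowen}
P\bigl(s\Psi_t-Z(t,s)\tau_t\bigr)=0\,.
\end{equation}
Lemma~\ref{key} says that $Z$ is uniformly bounded and that, for some fixed $\theta>0$,
\begin{equation}\label{squeeze}
Z(t,0)\le h(t)\,,\qquad\delta(t,s)\le Z(t,s)+e^{-\theta L}\,.
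\end{equation}

For bounded $z$ we have $|s\Psi_t-z\tau_t|_\cH\le C$. By Lemma~\ref{unif}, the derivatives of $P$ at this potential are then bounded independently of $L$. Proposition~\ref{holder}(ii), (\ref{slope}) and implicit differentiation of (\ref{bowen}) show that $Z$ is tame. By (\ref{squeeze}), $|h(t)-Z(t,0)|\le e^{-\theta L}$. Lemma~\ref{glue} now gives (1).

For (2), put $f(t)=\int\psi\,d\mu_t$ if $t\in\cN$. For the other small $t$, let $f(t)$ be the right derivative of $\delta(t,\cdot)$ at $0$. In both cases $\delta(t,s)\ge h(t)+sf(t)$ for all $s$, by Lemma~\ref{gap}(b) or by convexity. So (\ref{squeeze}) gives
$$
sf(t)\le Z(t,s)-Z(t,0)+e^{-\theta L}\le s\,\partial_sZ(t,0)+L^Cs^2+e^{-\theta L}\,.
$$
Taking $s=\pm e^{-\theta L/2}$, we get $|f(t)-\partial_sZ(t,0)|\le e^{-\theta L/3}$ for $L$ large. The function $\partial_sZ(\cdot,0)$ is tame, and Lemma~\ref{glue} applies again.
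\end{proof}

It remains to show that the horseshoes miss only an exponentially small part of the pressure.

\begin{lemma}\label{key}
There is $\theta>0$ such that, if $\epsilon$ is small and $\beta$ and $L$ are large, the following holds for all $t_0\in\cN$. The set $\cE$ is not empty, and in the range (\ref{range}) we have $|Z|\le C$ and (\ref{squeeze}).
\end{lemma}

\begin{proof}
{\bf Step I.} Suppose that $\cE\ne\emptyset$, and put $z=Z(t,0)\ge0$. By Lemma~\ref{free}, distinct words $w$ represent distinct elements $\gamma_w\in\Gamma$. If $w\in\cE^k$, then $d_t(p,\gamma_wp)\le S_k\tau_t+1$ on $[w]$. By (\ref{bowen}) and Lemma~\ref{unif}, the sums $\sum_{w\in\cE^k}e^{-zd_t(p,\gamma_wp)}$ are bounded below independently of $k$. So $Z(t,0)\le h(t)$. Since $|\Psi_t|\le\tau_t\sup|\psi|$, we also have $|Z(t,s)-Z(t,0)|\le|s|\sup|\psi|$. Thus $|Z|\le C$.

{\bf Step II.} Put $r'=r/(4K)$. Choose an open neighbourhood $U$ of $v$ in $TX$ such that, for small $t$, the geodesic of each $g_t$-unit vector in $U$ crosses $V(r')$ at a time in $(-1/4,1/4)$. Let $\theta$ be given by Lemma~\ref{gap}(a) for this $U$. For $\epsilon$ small and $L$ large we have
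\begin{equation}\label{room}
|s|\sup|\psi|\le\theta\,,\qquad\delta(t,s)>h(0)-\theta\,.
\end{equation}
Let $z$ be the larger of $h(0)-\theta$ and $Z(t,s)+e^{-\theta L}$. If $\cE$ is empty, let $z=h(0)-\theta$. We shall prove that (\ref{series}) converges at this $z$. By (\ref{room}), this shows both that $\cE\ne\emptyset$ and that (\ref{squeeze}) holds.

Suppose that $c_{t,\gamma}$ crosses $\Gamma V(r')$ exactly in $\gamma_1V(r'),\dots,\gamma_jV(r')$, in this order. Put $\gamma_0=1$ and $\gamma_{j+1}=\gamma$. Cut $c_{t,\gamma}$ at the crossings, and give the successive pieces the {\it labels} $\gamma_i^{-1}\gamma_{i+1}$. The product of the labels is $\gamma$. The first and the last piece are {\it end pieces}. Any other piece is {\it short} if its length is at most $L$, and {\it long} otherwise. A {\it run} is a maximal sequence of consecutive short pieces, labelled by the product of their labels.

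The {\it weight} of an arc $c$ is $\exp\int_c(s\psi-z)$. For each label, take the supremum of the weights of all end pieces with this label, and let $W_{\rm end}$ be the sum of these suprema. Define $W_{\rm long}$ and $W_{\rm run}$ in the same way. Then (\ref{series}) is at most
\begin{equation}\label{renewal}
W_{\rm end}+W_{\rm end}^2(1+W_{\rm run})\sum_{i\ge0}\bigl(W_{\rm long}(1+W_{\rm run})\bigr)^i\,.
\end{equation}

{\bf Step III.} Remove an arc of length $1/4$ from both ends of a piece. By the choice of $U$, what is left has no tangent vector in $\Gamma U$. Pieces of length at most $1/2$ have their labels in a fixed finite set. So, by Lemma~\ref{gap}(a), the pieces of length at most $u$ have at most $Ce^{(h(0)-4\theta)u}$ labels. A piece of length $u$ has weight at most $e^{-(h(0)-2\theta)u}$. Grouping the pieces by the integer part of their length, we get
$$
W_{\rm end}\le C\,,\qquad W_{\rm long}\le Ce^{-2\theta L}\,.
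$$

{\bf Step IV.} Up to translation, a short piece with label $b$ starts in $V(r')$ and ends in $bV(r')$. By (C3) its length lies in $(T+2,L]$. If $\beta$ is large, Lemma~\ref{tame} shows that the $g_{t_0}$-geodesic with the same endpoints starts in $V(2r')$, ends in $bV(2r')$, and is longer than $T+1$. By Lemmas \ref{cross}(c) and~\ref{free}, $b\in\cA(r/2)\subset\cS$. Also $|b|\le2L$.

In particular there are no runs if $\cE=\emptyset$. Otherwise, put $\Phi=s\Psi_t-z\tau_t$. By Step~I, $z$ is bounded, so $|\Phi|_\cH\le C$. By (\ref{slope}), $P(\Phi)\le-e^{-\theta L}$. Proposition~\ref{holder}(iii) applies to each run, and with Lemma~\ref{unif} it gives
$$
W_{\rm run}\le C\sum_{k\ge1}\sum_{w\in\cE^k}\sup_{[w]}e^{S_k\Phi}\le C\sum_{k\ge1}e^{kP(\Phi)}\le Ce^{\theta L}\,.
$$
Hence $W_{\rm long}(1+W_{\rm run})\le Ce^{-\theta L}<1$ for $L$ large, and (\ref{renewal}) is finite.
\end{proof}

Knieper's theorem enters only through the next lemma. Let $D$ be a closed $g_0$-ball around $p$, of radius at least $2$, with $\Gamma D=X$.

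\begin{lemma}\label{gap}
{\rm(a)} Let $U$ be an open neighbourhood of $v$ in $TX$. There are $C$ and $\theta\in(0,h(0)/4)$ such that, for all $t$ close enough to $0$ and all $u\ge0$, at most $Ce^{(h(0)-4\theta)u}$ elements $\gamma$ have the following property: some $g_t$-geodesic of length at most $u$ joins $D$ to $\gamma D$ and has no tangent vector in $\Gamma U$.

{\rm(b)} If $t\in\cN$, then $\delta(t,s)\ge h(t)+s\int\psi\,d\mu_t$ for all $s\in\real$.
\end{lemma}

\begin{proof}
Let $t\in\cN$, let $u_k\to\infty$ be integers, and let $E_k\subset\Gamma$ be finite sets with $\liminf u_k^{-1}\log\#E_k\ge h(t)$. For each $\gamma\in E_k$, let $c_\gamma$ be a $g_t$-geodesic of length $u_k$ from $D$ to $\gamma D$. We claim that, for every continuous function $\varphi$ on $TM$,
\begin{equation}\label{equi}
\frac1{u_k\#E_k}\sum_{\gamma\in E_k}\int_{c_\gamma}\varphi\longrightarrow\int\varphi\,d\mu_t\,.
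\end{equation}
Suppose that the projections of $c_\gamma$ and $c_{\gamma'}$ to $M$ stay within half the injectivity radius of each other. Then $c_\gamma$ stays that close to $ac_{\gamma'}$ for some $a\in\Gamma$, and both $a$ and $\gamma^{-1}a\gamma'$ lie in a fixed finite set. So a Bowen ball of length $u_k$ and fixed small radius contains the initial vector of $c_\gamma$ for only boundedly many $\gamma$. This is all that is needed in Misiurewicz's proof of the variational principle \cite[proof of Theorem 8.6]{Wa}. That proof shows that every limit of the averages in (\ref{equi}) is an invariant measure of entropy at least $h(t)$. By uniqueness, the limit is $\mu_t$.

(a) Let $G_t(u)$ be the set of $\gamma$ with the stated property for a geodesic of length exactly $u$. If $\#G_0(u)\ge e^{h(0)u}$ for all integers $u\ge1$, then (\ref{equi}) shows that $\mu_0$ gives no mass to the projection of $U$. But $\mu_0$ has full support. So $\#G_0(u_1)\le e^{(h(0)-4\theta)u_1}$ for some $u_1\ge1$ and some $\theta\in(0,h(0)/4)$.

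Since $D$ is compact and $U$ is open, $G_t(u_1)\subset G_0(u_1)$ for $t$ close to $0$. Cut a geodesic as in the statement into $j\le u/u_1$ arcs of length $u_1$ and one shorter arc. Since $\Gamma D=X$, this writes $\gamma$ as a product of $j$ elements of $G_0(u_1)$ and one element of a fixed finite set. Summing over $j$ gives (a).

(b) Choose $u_k$ so that the sets $E_k=\{\gamma\mid u_k\le d_t(p,\gamma p)<u_k+1\}$ satisfy $u_k^{-1}\log\#E_k\to h(t)$. Apply (\ref{equi}) to the restrictions of the $c_{t,\gamma}$ to $[0,u_k]$. By Jensen's inequality, the terms of (\ref{series}) with $\gamma\in E_k$ add up to at least
$$
\exp\Bigl(u_k\Bigl(h(t)+s\int\psi\,d\mu_t-z+o(1)\Bigr)\Bigr)\,.
$$
This proves (b).
\end{proof}

\section{Obtaining the linear response formula}\label{formula}

The proof of Theorem~\ref{main} also computes the derivatives. Take $\nu=1$ and $t_0=0$. We write $\tau=\tau_0$, $\Psi=\Psi_0$, $Z=Z(0,0)$ and $Z_s=\partial_sZ(0,0)$, and a dot denotes the $t$-derivative at $t=s=0$. Let $m_L$ be the equilibrium state of $-Z\tau$ on $\Omega$. The functions $\dot\tau$ and $\dot\Psi$ are given by the chain rule in terms of the solution $\alpha=\dot\pi$ of (\ref{tce}).

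\begin{theorem}\label{lrf}
Let $H$ and $R$ be the functions constructed in the proof of Theorem~\ref{main}. For each $k\ge0$,
\begin{equation}\label{limits}
H^{(k)}(0)=\lim_{L\to\infty}\partial_t^kZ(0,0)\,,\qquad R^{(k)}(0)=\lim_{L\to\infty}\partial_t^k\partial_sZ(0,0)\,,
\end{equation}
and the convergence is exponentially fast. In particular,
\begin{equation}\label{first}
H'(0)=-\frac{h(0)}2\int\dot g(w,w)\,d\mu_0(w)\,,
\end{equation}
and $R'(0)$ is the limit, as $L\to\infty$, of
$$
\frac1{\int\tau\,dm_L}\Bigl(\int(\dot\Psi-Z_s\dot\tau)\,dm_L-\sum_{j\in\integer}\int(\Psi-Z_s\tau)\cdot(Z\dot\tau+\dot Z\tau)\circ\sigma^j\,dm_L\Bigr)\,.
$$
\end{theorem}

In negative curvature, (\ref{first}) is the formula of \cite{KKW}.

\begin{proof}
The limits (\ref{limits}) are given by the last claim of Lemma~\ref{glue}. The first derivative of $P$ at $-Z\tau$ is $m_L$, so (\ref{bowen}) gives
$$
Z_s\int\tau\,dm_L=\int\Psi\,dm_L\,,\qquad\dot Z\int\tau\,dm_L=-Z\int\dot\tau\,dm_L\,.
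$$
The second derivative of $P$, on two functions of mean zero, is the sum of their correlations \cite[Chapter 4]{PP}. Applying $\partial_t\partial_s$ to (\ref{bowen}) thus shows that $\partial_t\partial_sZ(0,0)$ is the last expression in the statement.

For (\ref{first}), take $\psi(w)=\frac12\dot g(w,w)$. Let $\zeta(\omega)$ be the scalar product of $\alpha(\omega)$ with the tangent vector at $\pi_0(\omega)$ of the geodesic in Proposition~\ref{holder}(i). The first variation of length gives $\dot\tau=\Psi+\zeta\circ\sigma-\zeta$. So $\dot Z=-ZZ_s$, and we let $L\to\infty$.
\end{proof}

\section{Removing the rank one assumption}\label{rank}

\begin{theorem}\label{anyrank}
Let $g_t$, $t\in[0,1]$, be a smooth path of nonpositively curved metrics on a closed manifold $M$. Then the topological entropy of the geodesic flow of $g_t$ is a $C^\infty$ function on $[0,1]$.
\end{theorem}

We reduce this to Corollary~\ref{path} with three known results on a closed nonpositively curved manifold $M=X/\Gamma$.

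\begin{enumerate}
\item[(R1)] The dimension $k$ of the Euclidean de Rham factor of $X$, and the number $m$ of the other factors, are the same for all nonpositively curved metrics on $M$ \cite[Theorem A]{KKL}.
\item[(R2)] A finite index subgroup of $\Gamma$ has the form $\integer^k\times\Gamma_1\times\dots\times\Gamma_q$ and preserves each factor of a Riemannian splitting $X=\real^k\times Y_1\times\dots\times Y_q$. The group $\Gamma_j$ acts by translations on $\real^k$ and trivially on $Y_i$ for $i\ne j$. Each $N_j=Y_j/\Gamma_j$ is a closed manifold, which either has rank one or is an irreducible locally symmetric space of noncompact type and rank at least two. This combines Eberlein's splitting theorems \cite{Eb1,Eb2} with the rank rigidity theorem \cite{Ba,BuS}.
\item[(R3)] On a locally symmetric space as in (R2), every nonpositively curved metric is locally symmetric \cite{BGS,BE}.
\end{enumerate}

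\begin{proof}[Proof of Theorem~\ref{anyrank}]
We work near a parameter $t_*\in[0,1]$.

{\bf Step I.} We show that the de Rham splitting is smooth in $t$. Let $\mathcal C_t$ be the space of $g_t$-self-adjoint endomorphisms of $T_pX$ which commute with the holonomy of $(X,g_t)$. Its dimension is $m+k(k+1)/2$, which is constant by (R1). At $t_*$, finitely many loops suffice to define $\mathcal C_{t_*}$. For $t$ near $t_*$, the same loops define a space which contains $\mathcal C_t$ and has dimension at most $\dim\mathcal C_{t_*}$. This space is therefore $\mathcal C_t$. So $\mathcal C_t$ is the kernel of a smooth family of linear maps of constant rank.

Choose a smooth section of $\mathcal C_t$ which, at $t_*$, acts on the de Rham factors by distinct scalars. Its spectral projections near these scalars are smooth in $t$ and commute with the holonomy. Acting irreducibly and nontrivially is an open condition, so $m$ of them project onto non-Euclidean de Rham factors of $g_t$. By (R1), the remaining one projects onto the Euclidean factor. Parallel transport extends them to fields of projections on $X$, smooth in $t$. By continuity, the way in which $\Gamma$ permutes these fields does not depend on $t$.

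{\bf Step II.} Apply (R2) to $g_{t_*}$. Let $\Pi_{j,t}$ be the sum of the fields which continue the de Rham factors of $Y_j$, and let $Y_{j,t}$ be the corresponding factor of $(X,g_t)$. The field $\Pi_{j,t}$ is $\Gamma_j$-invariant. A partition of unity gives a smooth $\Gamma_j$-equivariant map $Y_j\to\real^k$. Its graph gives an equivariant embedding $\iota_j:Y_j\to X$.

The form $g_{j,t}=\iota_j^*\bigl(g_t(\Pi_{j,t}\cdot,\cdot)\bigr)$ descends to $N_j$, and at $t_*$ it is the given metric. So it is a smooth path of Riemannian metrics near $t_*$. Composing $\iota_j$ with the projection to $Y_{j,t}$ gives a local isometry from $(Y_j,g_{j,t})$ to $Y_{j,t}$. Both spaces are complete and simply connected, so it is an isometry. Hence $g_{j,t}$ is nonpositively curved, and the formula for the volume growth of a product gives
$$
h(g_t)^2=\sum_{j=1}^qh(g_{j,t})^2\,.
$$
If $q=0$, the entropy vanishes. Otherwise each term is positive, and it suffices to see that each is smooth.

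If $N_j$ has rank one, this is Corollary~\ref{path}. If not, (R3) shows that the de Rham factors of $Y_{j,t}$ are irreducible symmetric spaces of noncompact type. In each dimension there are finitely many of these up to scaling, and the curvature tensor tells them apart. So each factor changes only by scaling as $t$ varies. The square of its volume entropy is then a constant multiple of its scalar curvature, which is smooth in $t$ by Step~I. The sum of these squares is $h(g_{j,t})^2$.
\end{proof}

\begin{appendix}
\section{Uniform bounds on the pressure, and a gluing lemma}

For one fixed alphabet the first lemma is classical \cite{Bo,PP}. We need constants which do not depend on the alphabet (see \cite{KKM} for uniform bounds of this kind).

\begin{lemma}\label{unif}
For each $B>0$ and $k\ge1$ there is $C$ with the following property. For every finite nonempty alphabet $\cE$ and every real $\Phi\in\cH$ with $|\Phi|_\cH\le B$, the pressure is analytic near $\Phi$ in $\cH$, we have $\|D^kP(\Phi)\|\le C$, and
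$$
C^{-1}\le e^{-jP(\Phi)}\sum_{w\in\cE^j}\sup_{[w]}e^{S_j\Phi}\le C\,,\qquad\forall j\ge1\,.
$$
\end{lemma}

\begin{proof}
Put $\vartheta=2^{-1/2}$. Let $\omega^*$ be obtained from $\omega$ by replacing all $\omega_i$, $i<0$, by one fixed letter. Following Sinai, set
$$
\zeta(\omega)=\sum_{j\ge0}\bigl(\Phi(\sigma^j\omega)-\Phi(\sigma^j\omega^*)\bigr)\,,\qquad\Phi^+=\Phi-\zeta+\zeta\circ\sigma\,.
$$
Then $\sup|\zeta|\le|\Phi|_\cH$, and $\Phi^+$ is linear in $\Phi$ and depends only on $(\omega_i)_{i\ge0}$. Splitting the sum at $j=m/2$ gives $\var_m\Phi^+\le C|\Phi|_\cH\vartheta^m$ for $m\ge1$, with an absolute constant.

We now work on the one-sided shift. If $\omega$ and $\omega'$ share their first $m\ge0$ letters and $w\in\cE^j$, then
$$
|S_j\Phi^+(w\omega)-S_j\Phi^+(w\omega')|\le CB\vartheta^m\,.
$$
The positive eigenfunction of the transfer operator of $\Phi^+$ is a limit of normalized iterates of the function $1$, so its logarithm obeys the same bound. This gives the estimate on the sums over $\cE^j$. It also shows that the normalized transfer operator satisfies $\cL^jf(\omega)=\sum_{w\in\cE^j}p_w(\omega)f(w\omega)$, where
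$$
\sum_wp_w=1\,,\qquad p_w(\omega)\ge e^{-B'\vartheta^m}p_w(\omega')\,,
$$
and $B'$ depends only on $B$. With $|f|_\vartheta=\sup_{m\ge0}\vartheta^{-m}\var_mf$, we get
$$
\var_m\cL^jf\le\vartheta^{j+m}|f|_\vartheta+(1-e^{-B'\vartheta^m})\,\var_0f\,.
$$
So the pair $(|\cL^jf|_\vartheta,\var_0\cL^jf)$ is bounded by the image of $(|f|_\vartheta,\var_0f)$ under
$$
\begin{pmatrix}\vartheta^j&B'\\ \vartheta^j&1-e^{-B'}\end{pmatrix}.
$$
For some $j$ depending only on $B$, this matrix has spectral radius less than $1$. Hence the powers of $\cL$ converge exponentially to a rank one projection, for the norm $\sup|f|+|f|_\vartheta$, with constants depending only on $B$.

The operator $f\mapsto\cL(e^{\varphi^+}f)$ is holomorphic in $\varphi\in\cH$, and it is $O(\|\varphi\|)$-close to $\cL$ for $\|\varphi\|\le1$. By perturbation theory \cite{Ka}, its leading eigenvalue is holomorphic and within $1/2$ of $1$ on a ball whose radius depends only on $B$. For real $\varphi$ this eigenvalue is $e^{P(\Phi+\varphi)-P(\Phi)}$. Cauchy's estimates end the proof.
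\end{proof}

\begin{lemma}\label{glue}
Let $\cN\subset\real^\nu$ be compact and nonempty, let $f$ be a bounded function on a bounded neighbourhood of $\cN$, and let $\beta,\theta>0$. Suppose that for each $t_0\in\cN$ and each integer $L\ge L_0$ there is a tame function $f_{t_0,L}$ on $\{|t-t_0|<L^{-\beta}\}$ with $|f-f_{t_0,L}|\le e^{-\theta L}$. Then there are $H\in C^\infty(\real^\nu)$ and $C,\eta>0$ such that
$$
|f(t)-H(t)|\le C\exp\bigl(-\dist(t,\cN)^{-\eta}\bigr)\,.
$$
Moreover, each derivative of $f_{t_0,L}-H$ at $t_0$ tends to $0$ exponentially fast in $L$.
\end{lemma}

\begin{proof}
Put $O_L=\{\dist(\cdot,\cN)<L^{-\beta}/2\}$ and $O'_L=\{\dist(\cdot,\cN)\le L^{-\beta}/4\}$. Rescale a fixed periodic partition of unity of $\real^\nu$ so that its supports have diameter $L^{-\beta}/5$. For each of its functions $\chi$ whose support meets $O_L$, choose $t_0\in\cN$ such that this support lies in the domain of $f_{t_0,L}$. Let $f_L$ be the sum of the products $\chi f_{t_0,L}$. Then $f_L$ is tame on $\real^\nu$, and $|f-f_L|\le e^{-\theta L}$ on $O_L$.

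Let $\chi_L$ be the sum of those $\chi$ whose support meets $O'_L$. It is tame, supported in $O_L$, and equal to $1$ on $O'_L$. So $u_L=\chi_L(f_L-f_{L-1})$ is tame, and $\sup|u_L|\le Ce^{-\theta L}$. The Landau--Kolmogorov inequality
\begin{equation}\label{LK}
\|u\|_{C^k}\le C_k\|u\|_{C^0}^{1/2}\|u\|_{C^{2k}}^{1/2}
\end{equation}
shows that $H=f_{L_0}+\sum_{L>L_0}u_L$ converges in every $C^k$. On $O'_L$ the terms up to index $L$ add up to $f_L$, so $|f-H|\le Ce^{-\theta L}$ there. This gives the stated bound for any $\eta<1/\beta$.

Finally, $f_{t_0,L}-H$ is tame and $O(e^{-\theta L})$ on $\{|t-t_0|\le L^{-\beta}/4\}$. Multiply it by a tame cutoff equal to $1$ near $t_0$, and apply (\ref{LK}).
\end{proof}
\end{appendix}

\begin{thebibliography}{KKPW}

\bibitem[AMB]{AMB} S. Aubry, R. S. MacKay, and C. Baesens, \emph{Equivalence of uniform hyperbolicity for symplectic twist maps and phonon gap for Frenkel--Kontorova models}, Phys. D \textbf{56} (1992), 123--134.

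\bibitem[BS]{BS} V. Baladi and D. Smania, \emph{Alternative proofs of linear response for piecewise expanding unimodal maps}, Ergodic Theory Dynam. Systems \textbf{30} (2010), 1--20.

\bibitem[Ba]{Ba} W. Ballmann, \emph{Lectures on spaces of nonpositive curvature}, DMV Seminar 25, Birkh\"auser, 1995.

\bibitem[BE]{BE} W. Ballmann and P. Eberlein, \emph{Fundamental groups of manifolds of nonpositive curvature}, J. Differential Geom. \textbf{25} (1987), 1--22.

\bibitem[BGS]{BGS} W. Ballmann, M. Gromov, and V. Schroeder, \emph{Manifolds of nonpositive curvature}, Progr. Math. 61, Birkh\"auser, 1985.

\bibitem[Bo]{Bo} R. Bowen, \emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem[BCFT]{BCFT} K. Burns, V. Climenhaga, T. Fisher, and D. J. Thompson, \emph{Unique equilibrium states for geodesic flows in nonpositive curvature}, Geom. Funct. Anal. \textbf{28} (2018), 1209--1259.

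\bibitem[BuS]{BuS} K. Burns and R. Spatzier, \emph{Manifolds of nonpositive curvature and their buildings}, Publ. Math. IH\'ES \textbf{65} (1987), 35--59.

\bibitem[Co]{Co} G. Contreras, \emph{Regularity of topological and metric entropy of hyperbolic flows}, Math. Z. \textbf{210} (1992), 97--111.

\bibitem[Do]{Do} N. Dobbs, \emph{Nice sets and invariant densities in complex dynamics}, Math. Proc. Cambridge Philos. Soc. \textbf{150} (2011), 157--165.

\bibitem[Eb1]{Eb1} P. Eberlein, \emph{A canonical form for compact nonpositively curved manifolds whose fundamental groups have nontrivial center}, Math. Ann. \textbf{260} (1982), 23--29.

\bibitem[Eb2]{Eb2} P. Eberlein, \emph{Geometry of nonpositively curved manifolds}, University of Chicago Press, 1996.

\bibitem[KKL]{KKL} M. Kapovich, B. Kleiner, and B. Leeb, \emph{Quasi-isometries and the de Rham decomposition}, Topology \textbf{37} (1998), 1193--1211.

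\bibitem[Ka]{Ka} T. Kato, \emph{Perturbation theory for linear operators}, Springer, 1995.

\bibitem[KKPW]{KKPW} A. Katok, G. Knieper, M. Pollicott, and H. Weiss, \emph{Differentiability and analyticity of topological entropy for Anosov and geodesic flows}, Invent. Math. \textbf{98} (1989), 581--597.

\bibitem[KKW]{KKW} A. Katok, G. Knieper, and H. Weiss, \emph{Formulas for the derivative and critical points of topological entropy for Anosov and geodesic flows}, Comm. Math. Phys. \textbf{138} (1991), 19--31.

\bibitem[Kn]{Kn} G. Knieper, \emph{The uniqueness of the measure of maximal entropy for geodesic flows on rank 1 manifolds}, Ann. of Math. \textbf{148} (1998), 291--314.

\bibitem[KKM]{KKM} A. Korepanov, Z. Kosloff, and I. Melbourne, \emph{Explicit coupling argument for non-uniformly hyperbolic transformations}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{149} (2019), 101--130.

\bibitem[Ma]{Ma} A. Manning, \emph{Topological entropy for geodesic flows}, Ann. of Math. \textbf{110} (1979), 567--573.

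\bibitem[PP]{PP} W. Parry and M. Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque \textbf{187--188} (1990).

\bibitem[Po]{Po} M. Pollicott, \emph{Derivatives of topological entropy for Anosov and geodesic flows}, J. Differential Geom. \textbf{39} (1994), 457--489.

\bibitem[RL]{RL} J. Rivera-Letelier, \emph{A connecting lemma for rational maps satisfying a no-growth condition}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 595--636.

\bibitem[ST]{ST} B. Schapira and S. Tapie, \emph{Regularity of entropy, geodesic currents and entropy at infinity}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021), 1--68.

\bibitem[Wa]{Wa} P. Walters, \emph{An introduction to ergodic theory}, Grad. Texts in Math. 79, Springer, 1982.

\bibitem[Ya]{Ya} W. Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019), 7259--7323.

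\end{thebibliography}
\end{document}
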